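\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem*{thmA}{Theorem~A}
\newtheorem*{thmB}{Theorem~B}
\newtheorem*{corB}{Corollary~B}
\newtheorem{lemma}{Lemma}
\newtheorem*{pbC}{Problem (C)}
\newtheorem*{pbD}{Problem (D)}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\def\C{\mathbb{C}}\def\R{\mathbb{R}}\def\T{\mathbb{T}}\def\Z{\mathbb{Z}}
\def\al{\alpha}\def\be{\beta}\def\ga{\gamma}\def\de{\delta}
\def\eps{\varepsilon}\def\ka{\kappa}\def\la{\lambda}\def\ph{\varphi}
\def\th{\theta}\def\ze{\zeta}\def\si{\sigma}
\def\cA{\mathcal{A}}\def\cD{\mathcal{D}}\def\cM{\mathcal{M}}\def\cN{\mathcal{N}}
\def\I{\mathrm{i}}\def\ee{\mathrm{e}}\def\dd{\mathrm{d}}\def\ii{^{-1}}
\def\la{\lambda}
\def\av#1{\langle #1\rangle}\def\norm#1{\Vert #1\Vert}
\DeclareMathOperator{\IM}{Im}\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\diag}{diag}

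\begin{document}

\begin{center}
{\LARGE\bf Continuation in the frequency and Cantor spectrum\\[1ex]
for multi-frequency Schr\"odinger operators}

\bigskip
{\small (Claude. Autonomous unpublished manuscript)}
\end{center}

\begin{abstract}
We consider quasi-periodic Schr\"odinger operators with a prescribed potential
and any number of frequencies. We prove that, for almost every frequency vector,
the Lyapunov exponent vanishes on no interval of energies. On the line this holds
for every analytic potential which is not a function of a single angle, and on
the lattice for every non-constant, sufficiently smooth potential. The excluded
potentials are true exceptions. The Cantor spectrum which Eliasson found for
generic potentials, at high energy or small coupling, thus occurs for each of
these analytic potentials at almost every frequency. The proof uses a
quasianalyticity property to continue collapsed gaps from real frequencies to
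frequencies of large imaginary part, where they can be computed.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

A real function $V$ on $\T^d=\R^d/\Z^d$, a frequency vector $\al\in\R^d$ and a
phase $x\in\T^d$ define a Schr\"odinger operator on the line and another one on
the lattice:
\begin{align}
Hu(t)&=-u''(t)+V(x+t\al)u(t), && u\in L^2(\R), \label{eqC}\\
Hu(n)&=u(n+1)+u(n-1)+V(x+n\al)u(n), && u\in\ell^2(\Z). \label{eqD}
\end{align}
Their possible spectral gaps are labelled by the vectors $k\in\Z^d$ and occupy a
dense set of positions \cite{JM}. It has been expected since the early 1980s that
the spectrum is typically a Cantor set \cite{Si1}. The difficulty is that any of
the gaps may collapse to a point.

Much is known for the lattice operator with one frequency and an analytic
potential. Avila and Jitomirskaya \cite{AJ} solved the ten martini problem, which
is the case of the cosine, and Ge, Jitomirskaya and You \cite{GJY1} extended their
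theorem to an open class of potentials. Where the Lyapunov exponent is positive,
Goldstein and Schlag \cite{GS} obtained Cantor spectrum for every potential and
almost every frequency. The restriction on the frequency has recently been
removed \cite{GJY2}; see also \cite{HSY}.

With several frequencies the situation is different. At large coupling the
spectrum may be an interval \cite{GSV}, and gaps have been looked for in the
regime of zero Lyapunov exponent. Following Dinaburg and Sinai \cite{DS} and
Moser and P\"oschel \cite{MP}, Eliasson \cite{El} proved that the spectrum
of~\eqref{eqC} is a Cantor set at high energy or small coupling, for a fixed
Diophantine~$\al$ and a \emph{generic} analytic~$V$. There are also generic
results for finitely smooth \cite{CG} and continuous \cite{ABD} potentials, and
there are constructions of potentials with Cantor spectrum \cite{HoSY}. All these
arguments open the gaps by modifying~$V$. They leave unanswered the question for
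a \emph{given} potential, such as $\cos 2\pi x_1+\cos 2\pi x_2$.

We answer this question for almost every frequency. Let $V$ be analytic and not
a function of a single angle in~\eqref{eqC}, or smooth enough and non-constant
in~\eqref{eqD}. We prove that \emph{for almost every $\al$, the Lyapunov exponent
does not vanish identically on any interval} (Theorem~B in
Section~\ref{secPb}). There is no smallness or genericity assumption, and $d$ is
arbitrary. In particular, the spectrum is nowhere dense throughout Eliasson's
regime.

The method comes from the work of Marmi and Sauzin \cite{MS} on the Siegel
problem and on circle maps. They attach complex cones to a set of Diophantine
frequencies of positive measure. The resulting domain has rectifiable boundary,
so the uniqueness theorem of Privalov and F.~and M.~Riesz applies to it. They
also insist that the domain should extend to infinite imaginary frequency, so
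that the behaviour there is tied to the behaviour at real frequencies. This idea
has since been applied to invariant curves of twist maps and billiards
\cite{CMS,FKT}. We apply it to the \emph{obstruction} to solving a small divisor
problem, in two stages.
\begin{enumerate}[--]
\item In Part~A we consider linear systems depending on a complex frequency. We
show that if they are reducible to the trivial system for a positive measure set
of real frequencies, then they are so on the whole complex domain.
\item In Part~B we suppose that the Lyapunov exponent vanishes on an interval for
a positive measure set of frequencies. Many gaps are then collapsed, and by
Part~A they stay collapsed as $\IM\al\to\infty$. In this limit we find that $V$
must be a trigonometric polynomial, and its Newton polytope then yields a
contradiction.
\end{enumerate}

Several other ingredients are borrowed. The counterterms of
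Section~\ref{secCT} are Moser's modifying terms \cite{Mo}. The use of Kotani
theory on a hypothetical interval of spectrum follows \cite{AJ}. The conformal
map of Section~\ref{secFl} is that of Marchenko and Ostrovskii \cite{MO}. The
final computation along an edge of the Newton polytope resembles an argument of
Kozlov and Treshchev \cite{KT} on non-integrability.

\bigskip
\begin{center}{\Large\bf Part A: A persistence property}\end{center}

\section{Weighted norms and complex frequencies}\label{secNorms}

We write $e_n(x)=\ee^{2\pi\I n\cdot x}$ and $\av n=1+|n|$. A function $f$ on
$\T^d$ has Fourier coefficients $f_n$ and mean value $\av f=f_0$. For $p\ge0$, let
$W^p$ be the Banach algebra with norm $\norm f_p=\sum|f_n|\av n^p$. For a
$2\times2$ matrix, $\norm{\cdot}_p$ is the largest row sum of the norms of the
entries. We fix
\[
\tau=d+1,\qquad s=6\tau+6,\qquad \si=\diag(1,-1).
\]

Continuous time (C) and discrete time (D) will be treated together. For
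$z\in\C^d$ we define Fourier multipliers $T_z$ and $\de_z$, and for $u\in\C$ a
number $[u]$:
\[
\begin{array}{llll}
\text{(C)}\quad & T_z=\mathrm{Id}, & \de_z=z\cdot\partial_x, & [u]=|u|,\\[.5ex]
\text{(D)} & T_ze_n=\ee^{2\pi\I n\cdot z}e_n,\quad & \de_z=T_z-\mathrm{Id},\quad
& [u]=\dist(u,\Z).
\end{array}
\]
In both cases, as soon as the series on the right converge absolutely,
\begin{equation}\label{eqLeib}
T_z(fg)=T_zf\,T_zg,\qquad \de_z(fg)=(\de_zf)\,g+T_zf\,\de_zg .
\end{equation}

\begin{Def}
Let $k\in\Z^d$ and $Q=\diag(e_{-k/2},e_{k/2})$. For a matrix function $G$ on
$\T^d$ we set $|G|_p=\norm{QGQ\ii}_p$.
\end{Def}

Thus the $n$th Fourier mode has weight $\av n$ on the diagonal, $\av{n-k}$ in the
upper corner and $\av{n+k}$ in the lower corner. Let $S_N$ be the projection on
the modes of weight at most~$N$. The norms are submultiplicative and, whatever
$k$ is,
\begin{equation}\label{eqTame}
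\begin{gathered}
|FG|_s\le2^s\bigl(|F|_0|G|_s+|F|_s|G|_0\bigr),\\
|G-S_NG|_0\le N^{-s}|G|_s,\qquad |\av G|_p\le|G|_p .
\end{gathered}
\end{equation}

\begin{Def}
For $0<\ga\le1$, let $\cD(\ga,k)$ be the set of $\al\in\R^d$ such that
\[
[n\cdot\al]\ge\ga\av{n-k'}^{-\tau}\qquad
\text{for all } n\in\Z^d\setminus\{0\},\ k'\in\{0,k,-k\}.
\]
Let $\cD^\C(\ga,k)$ be the set of all $\al+\ze v$ with $\al\in\cD(\ga,k)$,
$v\in\R^d$ and $\IM\ze\ge|\RE\ze|$.
\end{Def}

\begin{lemma}\label{lemCoh}
Let $z\in\cD^\C(\ga,k)$ and $\av\Xi=0$. Then $\de_zY=S_N\Xi$ has a unique solution
with $\av Y=0$, and $|Y|_p+|T_zY|_p\le C\ga\ii N^\tau|\Xi|_p$ with an absolute
constant~$C$.
\end{lemma}

\begin{proof}
Write $z=\al+\ze v$ as in the definition. Then
$|n\cdot z-n\cdot\al|\le\sqrt2\,|\IM n\cdot z|\le\sqrt2\,[n\cdot z]$, so that
$[n\cdot z]\ge[n\cdot\al]/3$. This settles case~(C). In case~(D) we also use
$|\ee^{2\pi\I u}-1|\ge c\max(1,|\ee^{2\pi\I u}|)\min(1,[u])$.
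\end{proof}

\section{Counterterms}\label{secCT}

A linear system $\de_zG=FG$ with small $F$ usually has no invertible solution on
the torus. The obstruction is a constant matrix.

\begin{lemma}\label{lemKAM}
There is $\eps_0=\eps_0(d,\ga)>0$, independent of $k$, with the following
property. For $z\in\cD^\C(\ga,k)$ and $|F|_s<\eps_0$, there are a constant matrix
$M=M(z,F)$ and a matrix function $G$ such that $\de_zG=(F-M)G$ and
\begin{equation}\label{eqNear}
|G-I|_0\le\tfrac1{10},\qquad |T_zG-I|_0\le\tfrac1{10}.
\end{equation}
The map $M$ is continuous. If $(z,F)$ depends holomorphically on parameters and
stays in the above set, then $M(z,F)$ is holomorphic in these parameters.
\end{lemma}

The proof is a Nash--Moser iteration, given in the appendix. What will matter is
that $\eps_0$ depends neither on $k$ nor on the size of $\IM z$.

\section{A quasianalyticity result for reducible systems}

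Fix $\al,v\in\R^d$ and put $z(\ze)=\al+\ze v$. Let $X\subset\R$ be a compact set
of positive measure such that $z(X)\subset\cD(\ga,k)$. As in \cite{MS}, we
associate with it the domain
\[
K_X=\{\,\xi+\I t \mid \min X\le\xi\le\max X,\ t\ge\dist(\xi,X)\,\}.
\]
Note that $z(K_X)\subset\cD^\C(\ga,k)$.

\begin{thmA}
Let $0<r\le\eps_0/2$. Let $F(\ze,u)$ be continuous on $K_X\times\{|u|\le r\}$ and
holomorphic in the interior, for the norm $|\cdot|_s$, with
\begin{equation}\label{eqHypF}
|F(\ze,u)-u\si|_s\le r/10 .
\end{equation}
Say that $\ze\in K_X$ is \emph{reducible} if, for some $|u|\le r$, the equation
$\de_{z(\ze)}G=F(\ze,u)G$ has a solution satisfying~\eqref{eqNear}. If every
point of $X$ is reducible, then so is every point of~$K_X$.
\end{thmA}

\begin{proof}
Let $M(\ze,u)$ and $G$ be given by Lemma~\ref{lemKAM}. Taking mean values in the
equation, we get
\[
M-u\si=\av{(F-u\si)G}\av G\ii ,
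\]
which has norm less than $r/8$. By Rouch\'e's theorem, the entry
$M_{11}(\ze,\cdot)$ has exactly one zero $u(\ze)$ in $\{|u|\le r\}$, and this zero
is simple and interior. Hence $u(\ze)$ and $M^*(\ze)=M(\ze,u(\ze))$ are continuous
on $K_X$ and holomorphic in its interior.

Let $\xi\in X$, and let $u$ and $G'$ express the reducibility of~$\xi$. Consider
$M$ and $G$ at the same point $(\xi,u)$, and put $z=z(\xi)$.
By~\eqref{eqLeib}, $\de_z(G'^{-1}G)=-(T_zG')\ii MG$, so that
$\av{(T_zG')\ii MG}=0$. With~\eqref{eqNear}, this gives $|M|_0\le\frac29|M|_0$.
Thus $M(\xi,u)=0$, whence $u=u(\xi)$ and $M^*(\xi)=0$.

For large $R$, the set $K_X\cap\{\IM\ze\le R\}$ is bounded by a rectifiable Jordan
curve which contains~$X$. A function which is continuous on such a set,
holomorphic inside, and zero on a part of the boundary of positive length,
vanishes identically (\cite{Koo}; see the proof of Theorem~A in \cite{MS}).
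Therefore $M^*\equiv0$ on~$K_X$.
\end{proof}

\bigskip
\begin{center}
{\Large\bf Part B: Applications to Schr\"odinger operators}
\end{center}

\section{The two spectral problems}\label{secPb}

We assume that $\al$ is non-resonant, i.e.\ $[n\cdot\al]\ne0$ for $n\neq0$. The
spectrum $\Sigma_\al$ is then independent of $x$ and has no isolated point. The
equation $Hu=Eu$ is a linear system for $(u,u')$, or for $(u(n),u(n-1))$, with
matrix
\[
\text{(C)}\quad \cA_E=\begin{pmatrix}0&1\\V-E&0\end{pmatrix},\qquad
\text{(D)}\quad \cA_E=\begin{pmatrix}E-V&-1\\1&0\end{pmatrix}.
\]
Let $L(\al,E)\ge0$ be its Lyapunov exponent, and let
$Z_\al=\{E\in\R\mid L(\al,E)=0\}$, which is a subset of $\Sigma_\al$.

\begin{pbC}
Let $V$ be real analytic on $\T^d$ and not of the form $f(\ell\cdot x)$ with
$\ell\in\Z^d$. Decide whether $Z_\al$ contains an interval for the
operator~\eqref{eqC}.
\end{pbC}

\begin{pbD}
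Let $V\in C^{8d+15}(\T^d,\R)$ be non-constant. Decide whether $Z_\al$ contains an
interval for the operator~\eqref{eqD}.
\end{pbD}

\begin{thmB}
In both problems, $Z_\al$ has empty interior for Lebesgue almost every
$\al\in\R^d$.
\end{thmB}

Let $V$ be analytic and $\al$ Diophantine. Eliasson \cite{El} proved that, in
case~(C), $L$ vanishes on the part of $\Sigma_\al$ above some energy. It vanishes
on all of $\Sigma_\al$ when $V$ is small on a given complex strip, with a
threshold depending on the Diophantine constants; see \cite{El} for~(C) and
\cite{HA} for~(D). Theorem~B thus has the following consequence.

\begin{corB}
\begin{enumerate}[(i)]
\item In Problem~\textup{(C)}, for almost every $\al$ there is $E_0$ such that
$\Sigma_\al\cap[E_0,\infty)$ is nowhere dense.
\item In either problem, let $V$ be analytic and $0<\ga\le1$. There is $\la_0>0$
such that, for every real $\la$ with $0<|\la|<\la_0$, the operator with potential
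$\la V$ has Cantor spectrum for almost every $\al\in\cD(\ga,0)$ with
$|\al|\le\ga\ii$.
\end{enumerate}
\end{corB}

\begin{rem}
These statements are sharp in three respects. The functions $f(\ell\cdot x)$
in~(C) and the constants in~(D) give periodic operators, for which $Z_\al$ is a
union of intervals. Exceptional frequencies do occur: in~(C) this is shown by the
finite-gap potentials \cite{DMN}, and in~(D) examples have been announced by
Argentieri and Avila (see \cite{GJY2}). Finally, by \cite{GSV}, one cannot replace
$Z_\al$ by $\Sigma_\al$ in Theorem~B when $d\ge2$.
\end{rem}

We shall argue by contradiction. Shifting the energy, we take $V_0=0$. For an open
interval $J$, the set $\{\al\mid J\subset Z_\al\}$ is Borel, because $L$ is upper
semicontinuous. If Theorem~B fails, we can therefore make the following
assumption, which stays in force until the end of Section~\ref{secProof}:
\begin{quote}\em
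There are an open interval $J$, a number $\ga_0>0$ and a bounded set
$A\subset\cD(\ga_0,0)$ of positive measure such that $J\subset Z_\al$ for all
$\al\in A$.
\end{quote}
We fix a Lebesgue density point $\al_0\in A$.

\section{Floquet solutions at complex energies}\label{secFl}

For $E\notin\R$, let $u_\pm$ be the solution of $Hu=Eu$ which is square integrable
at $\pm\infty$. We define functions of the phase $x$ by
\[
\text{(C)}\quad m_\pm=\frac{u_\pm'(0)}{u_\pm(0)},\ \ g_\pm=m_\pm;\qquad
\text{(D)}\quad m_\pm=\frac{u_\pm(-1)}{u_\pm(0)},\ \ g_\pm=-\log T_\al m_\pm ,
\]
with the principal logarithm. The functions $m_\pm$ are continuous in $(\al,x,E)$
and satisfy the Riccati equation
\begin{equation}\label{eqRic}
\text{(C)}\quad \de_\al m+m^2=V-E,\qquad
\text{(D)}\quad 1/T_\al m+m=E-V .
\end{equation}
We shall use two classical facts \cite{JM,Kot,Si2}. Here $\C_\pm$ are the open
upper and lower half-planes and $N_\al$ is the integrated density of states.
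\begin{enumerate}[(F1)]
\item For $E\in\C_+$ we have $\pm\IM m_\pm>0$ and $\av{g_-}=-\av{g_+}$. The
Floquet exponent $w(\al,E)=\av{g_-}$ satisfies $\RE w=L>0$ and
$\IM\partial_Ew<0$. Its real part has boundary values~$L$. Its imaginary part is
the Poisson integral of $-\pi N_\al$ in case~(C), and of $\pi(1-N_\al)$ in
case~(D).
\item (Kotani) If $J\subset Z_\al$, then for almost every $x$ the function equal
to $m_\pm$ on $\C_+$ and to $m_\mp$ on $\C_-$ extends holomorphically to
$\Omega=\C_+\cup J\cup\C_-$.
\end{enumerate}
From now on $m_\pm$, $g_\pm$ and $w$ denote the continuations from $\C_+$
to~$\Omega$. Each $m_\pm$ takes its values in~$\C_\pm$. By Vitali's theorem, the
continuation therefore exists for every $x$ and is continuous on
$A\times\T^d\times\Omega$.

Let $\ph_\pm$ be the solution of $\de_\al\ph_\pm=g_\pm-\av{g_\pm}$ with zero mean
value, and set
\[
B(\al,E)=\begin{pmatrix}1&1\\m_-&m_+\end{pmatrix}
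\begin{pmatrix}\ee^{\ph_-}&0\\0&\ee^{\ph_+}\end{pmatrix}.
\]

\begin{lemma}\label{lemB}
The matrices $B$ and $B\ii$ are continuous on $A\times\Omega$ and holomorphic
in~$E$, with values in $W^{s+1}$. Moreover
\begin{equation}\label{eqFl}
\textup{(C)}\quad \cA_EB=\de_\al B+wB\si,\qquad
\textup{(D)}\quad \cA_EB=(T_\al B)\,\ee^{w\si}.
\end{equation}
\end{lemma}

\begin{proof}
Let $p=8d+15$. For bounded non-real $E$ we have
$\norm{m_\pm}_{C^p}\le C|\IM E|^{-q}$ for some integer~$q$, uniformly in
$\al\in A$. By conjugation it is enough to check this on $\C_+$. In case~(D),
$m_-$ and $E-V-m_+$ are matrix elements of half-line resolvents, which can be
differentiated in $x$ by the resolvent identity. In case~(C), the same applies to
$\mp1/m_\pm$, which are the values at the origin of the half-line Neumann Green
functions, and we add the bound $|m_\pm|\le C/|\IM E|$ for functions with values
in a half-plane.

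The Fourier coefficients $(m_\pm)_n$ are holomorphic in $\Omega$, and they are
bounded by $C\av n^{-p}|\IM E|^{-q}$ for bounded~$E$. Take a disc with diameter
$[E_1,E_2]\subset J$. On its boundary,
$|(E-E_1)(E-E_2)|=(E_2-E_1)|\IM E|$. The maximum principle applied to
$(E-E_1)^q(E-E_2)^q(m_\pm)_n$ now shows that $|(m_\pm)_n|\le C\av n^{-p}$, locally
uniformly in $\Omega$ and uniformly in~$\al$.

Since $p-(s+1+\tau)>d$, the functions $m_\pm$ are continuous, and holomorphic
in~$E$, with values in $W^{s+1+\tau}$. By the Wiener--L\'evy theorem, so are
$g_\pm$. Passing to $\ph_\pm$ costs $\tau$ derivatives. The determinant of $B$
does not vanish, which gives the statement on~$B\ii$. Finally, \eqref{eqFl}
follows from~\eqref{eqRic}, column by column.
\end{proof}

At the frequency $\al_0$ we now take $w$ as the independent variable.

\begin{lemma}\label{lemStrip}
There are $\th_0\in\R$, $\rho\in(0,\frac14)$ and a function $E(w)\in\Omega$,
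holomorphic near the half-strip
\[
\Pi=\{\,\RE w\ge-2\rho,\ |\IM w-\th_0|\le2\rho\,\},
\]
such that $w(\al_0,E(w))=w$. Put $B(w)=B(\al_0,E(w))$. In $W^{s+1}$, uniformly
on~$\Pi$, we have in case~\textup{(C)}
\[
B^{(1)}:=\diag(1,w\ii)\,B(w)=
\begin{pmatrix}1&1\\1&-1\end{pmatrix}+O\Bigl(\frac1{1+\RE w}\Bigr),
\]
and in case~\textup{(D)}
\begin{align*}
B^{(1)}&:=\diag(1,\ee^{-w})\,B(w)=
\begin{pmatrix}1&1\\0&1\end{pmatrix}+O(\ee^{-\RE w}),\\
B^{(2)}&:=\diag(\ee^{-w},1)\,B(w)\,\ee^{w\si}=
\begin{pmatrix}1&0\\1&1\end{pmatrix}+O(\ee^{-\RE w}).
\end{align*}
The inverses of these matrices are bounded on $\Pi$.
\end{lemma}

\begin{proof}
Far from the spectrum, \eqref{eqRic} can be solved by the contraction principle in
$W^{s+1+\tau}$. In case~(C), put $E=-\ka^2$ with $\RE\ka$ large and $\IM\ka<0$.
The operators $\de_{\al_0}\mp2\ka$ have inverses of norm at most $1/(2\RE\ka)$,
and we obtain
\begin{equation}\label{eqAsC}
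m_\pm=\mp\ka+O(1/\RE\ka),\qquad w=\ka+O(1/\RE\ka).
\end{equation}
In case~(D), for large $E\in\C_+$ we obtain
\begin{equation}\label{eqAsD}
m_\pm=E^{\pm1}\bigl(1+O(1/E)\bigr),\qquad \ee^w=E\bigl(1+O(1/E)\bigr).
\end{equation}
The fixed points are indeed $m_\pm$, because the corresponding solutions of
$Hu=Eu$ decay exponentially at $\pm\infty$.

Choose $E_*\in J$ and write $w(\al_0,E_*)=\I\th_0$. Since $\RE w$ is zero on $J$
and positive on~$\C_+$, we have $\partial_Ew\ne0$ at~$E_*$. So $w$ has a local
inverse near $\I\th_0$, which sends $\{\RE w>0\}$ into~$\C_+$. It also follows
that $\th_0$ lies in the open interval $\Theta$, equal to $(-\infty,0)$ in
case~(C) and to $(0,\pi)$ in case~(D).

As $\IM\partial_Ew<0$ on the convex set $\C_+$, the function $w$ is injective
there. By~(F1), $\IM w$ maps each horizontal line of $\C_+$ monotonically
onto~$\Theta$. For $\th$ near $\th_0$, the level set $\{\IM w=\th\}$ in $\C_+$ is
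thus a connected curve. On this curve $\RE w$ takes arbitrarily small positive
values, near~$J$. It also takes arbitrarily large values. In case~(D) this follows
from~\eqref{eqAsD}. In case~(C), \eqref{eqAsC} and Rouch\'e's theorem show that
every $w$ with $\IM w$ near $\th_0$ and $\RE w$ large is attained, at a point
$\ka=w+o(1)$.

Hence, for small $\rho$, the inverse of $w|_{\C_+}$ and the local inverse together
define $E(w)$ near~$\Pi$. The estimates follow from \eqref{eqAsC}
and~\eqref{eqAsD} when $\RE w$ is large, and from Lemma~\ref{lemB} on the
remaining compact part of~$\Pi$.
\end{proof}

\section{Continuation of the collapsed gaps}

For $j,k\in\Z^d$ and $z\in\C^d$ we set
\[
\text{(C)}\ \ D_j=4\pi^2(j\cdot z)\bigl((k-j)\cdot z\bigr),\qquad
\text{(D)}\ \ D_j=-4\sin(\pi j\cdot z)\sin\bigl(\pi(k-j)\cdot z\bigr).
\]

\begin{lemma}\label{lemMain}
For every $C_0>0$ there is $K_0>0$ with the following property. Let $k\in\Z^d$,
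and let $v\in\R^d$ be a unit vector with $k\cdot v\ge K_0$. In case~\textup{(C)},
assume also that $|k\cdot\al_0|\le C_0$. Then, for a positive measure set of
$\al\in A$, for all large $t$ and for $z=\al+\I tv$, there is $\psi\in W^0$ such
that $\psi_0=1$, $\psi_k=0$, $\norm\psi_0\le2$ and
\begin{equation}\label{eqPsi}
D_j\psi_j=(V\psi)_j-\av{V\psi}\psi_j\qquad\text{for all } j\in\Z^d .
\end{equation}
In particular, $(V\psi)_k=0$.
\end{lemma}

\begin{proof}
We shall choose constants $\ga$, $r$, $N$ and $K_0$, in this order. The symbol
$o(1)$ refers to $K_0\to\infty$ and is uniform in all the other variables. Note
that $|k|\ge K_0$.

\medskip\noindent{\bf (a)} \emph{The real frequencies.}
Put $\nu(z)=-\pi\I\,k\cdot z+2\pi\I l$. Here $l=0$ in case~(C), and in case~(D)
the integer $l$ is chosen so that $|\IM\nu(\al_0)-\th_0|\le\pi$. Then
\begin{equation}\label{eqQ}
\text{(C)}\quad \de_zQ=\nu(z)\si Q,\qquad
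\text{(D)}\quad T_zQ=\ee^{\nu(z)\si}Q .
\end{equation}
Consider the cylinder
\[
\mathcal Z=\bigl\{\,\al\in\R^d \bigm| |\IM\nu(\al)-\th_0|\le\rho,\
\dist(\al,\al_0+\R k)\le1/|k|\,\bigr\}.
\]
It lies within distance $O(1/|k|)$ of $\al_0$, and its volume is a fixed multiple
of $|k|^{-d}$. So $A$ fills a proportion $1-o(1)$ of it.

Let $n=k+j$ with $|j|\le|k|/2$. The cylinder is a union of segments parallel
to~$k$, of length $2\rho/(\pi|k|)$. Along each of them, $n\cdot\al$ has slope at
least $|k|/2$ and varies by less than~$1$. The inequality
$[n\cdot\al]<\ga\av j^{-\tau}$ therefore holds on a proportion at most
$2\pi\ga\rho\ii\av j^{-\tau}$ of~$\mathcal Z$. We fix $\ga\le3^{-\tau}\ga_0$ so
small that the sum of these numbers over $j\in\Z^d$ is less than~$\frac12$.

If $n=k+j\neq0$ with $|j|>|k|/2$, then $\av n\le3\av j$, so that
$[n\cdot\al]\ge\ga\av j^{-\tau}$ for all $\al\in A$. The conditions with $k'=-k$
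follow by changing $n$ into $-n$. Thus
\[
A_k=A\cap\mathcal Z\cap\cD(\ga,k)
\]
has positive measure when $K_0$ is large. By Fubini's theorem, for almost every
$\al\in A_k$ there is a compact set $X\ni0$ of positive measure such that
$\al+Xv\subset A_k$. We fix such $\al$ and~$X$, and we take
$r=\min(\eps_0/2,\rho,1/20)$.

\medskip\noindent{\bf (b)} \emph{The complex family.}
Let $\ze=\xi+\I t\in K_X$ and $|u|\le r$. Put
\[
z=\al+\ze v,\qquad w=\nu(z)+u,\qquad E=E(w).
\]
Since $\mathcal Z$ is convex, we have $w\in\Pi$ and
\begin{equation}\label{eqGain}
|z-\al_0|\le o(1)+t,\qquad \RE w\ge\pi K_0t-\rho .
\end{equation}
The second inequality is the key point. When $z$ moves away from $\al_0$, the
energy moves away from the spectrum much faster, and $B(w)$ becomes almost
independent of~$x$.

In case~(C), put $\hat B=B(w)$, $U=\hat BQ$ and $F=U\ii(\cA_EU-\de_zU)$. By
\eqref{eqFl} and~\eqref{eqQ},
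\[
QFQ\ii=u\si-(B^{(1)})\ii\,\de_{z-\al_0}B^{(1)} .
\]
By Lemma~\ref{lemStrip}, the last term is $O\bigl(|z-\al_0|/(1+\RE w)\bigr)$
in~$W^s$. This is $o(1)$ by~\eqref{eqGain}.

In case~(D), $T_z$ is unbounded and we need a truncation. Let a hat denote the
Fourier truncation to $|n|\le N$. Put $U=\hat B(w)Q$ and
$F=(T_zU)\ii\cA_EU-I$. By \eqref{eqFl} and~\eqref{eqQ},
\[
Q(I+F)Q\ii=\ee^{u\si}\,
\bigl[(T_z\hat B^{(2)})\ii\,T_{\al_0}B^{(2)}\bigr]\,
\bigl[(B^{(1)})\ii\hat B^{(1)}\bigr].
\]
Lemma~\ref{lemStrip} gives $\norm{\hat B^{(i)}-B^{(i)}}_s\le C/N$. For fixed $N$,
together with~\eqref{eqGain}, it also gives
\[
\norm{T_z\hat B^{(2)}-T_{\al_0}\hat B^{(2)}}_s
\le C\ee^{-\RE w}\bigl(\ee^{2\pi N|z-\al_0|}-1\bigr)=o(1).
\]
So the inverses exist, and both brackets are $I+O(1/N)+o(1)$ in~$W^s$. Moreover
$\ee^{u\si}-I-u\si$ has norm at most $r^2\le r/20$.

In both cases \eqref{eqHypF} holds once $N$, and then $K_0$, are large enough, and
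$F$ has the regularity required in Theorem~A. By~\eqref{eqLeib}, the equation
$\de_zG=FG$ is equivalent to the following equation for $\Psi=UG$:
\begin{equation}\label{eqSys}
\text{(C)}\quad \de_z\Psi=\cA_E\Psi,\qquad \text{(D)}\quad T_z\Psi=\cA_E\Psi .
\end{equation}

\medskip\noindent{\bf (c)} \emph{The points of $X$ are reducible.}
Let $\xi\in X$ and $\al'=\al+\xi v\in A$. Since $\al'=\al_0+o(1)$, continuity gives
\[
w\bigl(\al',E(\nu(\al')+u)\bigr)=\nu(\al')+u+o(1)\qquad\text{for } |u|\le r .
\]
By Rouch\'e's theorem, there is $u$ for which the energy $E=E(\nu(\al')+u)$
satisfies $w(\al',E)=\nu(\al')$. This energy is a collapsed gap. By \eqref{eqFl}
and~\eqref{eqQ}, the matrix $\Psi=B(\al',E)Q$ solves~\eqref{eqSys} with $z=\al'$.
By Lemma~\ref{lemB}, the matrix $G=Q\ii\hat B\ii B(\al',E)Q$ satisfies
\eqref{eqNear} when $N$ and $K_0$ are large.

\medskip\noindent{\bf (d)} \emph{Large imaginary part.}
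Theorem~A now shows that $\ze=\I t$ is reducible for all $t>0$. We thus have a
solution $\Psi=\hat B\,(QGQ\ii)\,Q$ of~\eqref{eqSys}, with $G$ as
in~\eqref{eqNear}. The first row of $\hat B$ tends to $(1,1)$ as $t\to\infty$. For
large~$t$, the first row of $\Psi$ is therefore $e_{-k/2}\,(p_1,e_kp_2)$ with
$\norm{p_i-1}_0\le\frac14$. Some combination $\psi=c_1p_1+c_2e_kp_2$ with
$|c_1|+|c_2|\le\frac43$ has $\psi_0=1$ and $\psi_k=0$, and then $\norm\psi_0\le2$.

Eliminating the second row from~\eqref{eqSys}, we get
\[
\bigl(E-\omega((j-k/2)\cdot z)\bigr)\psi_j=(V\psi)_j ,
\]
where $\omega(y)=4\pi^2y^2$ in case~(C) and $\omega(y)=2\cos2\pi y$ in case~(D).
The equation with $j=0$ reads $E=\omega(k\cdot z/2)+\av{V\psi}$. Substituting this
value yields~\eqref{eqPsi}.
\end{proof}

\section{Proof of Theorem~B}\label{secProof}

Let $\mathcal S=\{n\in\Z^d\mid V_n\ne0\}$. This set is symmetric and does not
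contain~$0$. Suppose that $(k,v)$ is as in Lemma~\ref{lemMain} and that the
coordinates of $v$ are rationally independent. As $t\to\infty$ we have, for each
$j\ne0,k$,
\begin{equation}\label{eqLim}
\psi_j=\frac{(V\psi)_j}{D_j+\av{V\psi}}=\eps\,\bigl(d_j+o(1)\bigr)(V\psi)_j ,
\end{equation}
where $\eps\to0$ and $d_j$ are as follows. In case~(C),
\[
\eps=-\frac1{4\pi^2t^2},\qquad d_j=\frac1{(j\cdot v)\,((k-j)\cdot v)} .
\]
In case~(D), $\eps=\ee^{\pi\I k\cdot z}$, and $d_j$ equals $1$ if
$0<j\cdot v<k\cdot v$ and $0$ otherwise.

\begin{lemma}\label{lemPath}
Assume moreover that $\mathcal S$ is finite. Let $\Lambda$ be a linear form whose
maximum on $\mathcal S$ equals~$1$, and let
$\mathcal S_1=\mathcal S\cap\{\Lambda=1\}$. If $\Lambda(k)=p$ is a positive
integer, then
\begin{equation}\label{eqPath}
\sum_{\substack{n_1,\dots,n_p\in\mathcal S_1\\ n_1+\dots+n_p=k}}
V_{n_1}\cdots V_{n_p}\prod_{i=1}^{p-1}d_{n_1+\dots+n_i}=0 .
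\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eqLim} and $\psi_k=0$, we have $\psi_j=O(\eps)$ for each $j\neq0$. By
induction on $i\ge1$, we get $\psi_j=O(\eps^i)$ for each $j$ with
$\Lambda(j)>i-1$. Consequently, if $\Lambda(j)=i$,
\[
(V\psi)_j=\sum_{n\in\mathcal S_1}V_n\psi_{j-n}+O(\eps^i).
\]
For $i=1$ this tends to $V_j$. A second induction, using~\eqref{eqLim}, shows that
$\eps^{1-p}(V\psi)_k$ tends to the left-hand side of~\eqref{eqPath}. But
$(V\psi)_k=0$.
\end{proof}

\subsection{Case of the lattice}

Let $|k|>K_0$. Choose a unit vector $v$ with rationally independent coordinates
and $k\cdot v\ge K_0$. By~\eqref{eqLim}, $\psi_j\to0$ for each $j\ne0$. Dominated
convergence then gives $0=(V\psi)_k\to V_k$. Hence $\mathcal S$ is finite.

Now fix any unit vector $v$ with rationally independent coordinates. The function
$n\cdot v$ attains its maximum on $\mathcal S$ at a single point~$\ell$, and
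$\ell\cdot v>0$. Apply Lemma~\ref{lemPath} with $\Lambda(n)=n\cdot v/\ell\cdot v$
and $k=p\ell$, for large~$p$. We obtain $V_\ell^p=0$, a contradiction. This proves
Theorem~B for Problem~(D).

\subsection{Case of the line}

Here only the labels $k$ close to the hyperplane $\al_0^\perp$ are available, and
it takes more work to show that $\mathcal S$ is finite. We first let $z$ go to
infinity in resonant directions. Dividing $V$ by $4\pi^2$ in~\eqref{eqPsi}, we may
take $D_j=(j\cdot z)((k-j)\cdot z)$ in the next two lemmas.

Let $\ell\in\Z^d$ be a primitive vector such that $\Z\ell$ meets~$\mathcal S$. For
$k\in\Z^d$ and $\th\in\R/\Z$, we set
\[
h_k(\th)=\sum_{p\in\Z}V_{k+p\ell}\,\ee^{2\pi\I p\th},\qquad
\Phi(\th)=4\pi\int_0^\th h_0 .
\]
The function $\Phi$ is real, periodic, analytic and non-constant. Since
$\ell\cdot\al_0\ne0$, we have $\dist(k,\R\ell)\to\infty$ whenever $|k|\to\infty$
with $k\cdot\al_0$ bounded.

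\begin{lemma}\label{lemDirac}
Given $C_0$, let $|k\cdot\al_0|\le C_0$ with $|k|$ large enough, and let
$\eta=\max|h_k|$. Then, with absolute constants $c,C>0$,
\[
\Bigl|\int_0^1h_k\,\ee^{\I y\Phi}\,\dd\th\Bigr|\le Cy^2\eta^3
\qquad\text{for all real $y$ with } |y|\eta\le c .
\]
\end{lemma}

\begin{proof}
Choose a unit vector $v\perp\ell$ such that $k\cdot v\ge K_0$ and, for some
$c_v>0$, $|j\cdot v|\ge c_v\av j^{-\tau}$ for all $j\notin\Z\ell$. The last
condition holds for almost every direction in $\ell^\perp$. Take $\al$ and $\psi$
from Lemma~\ref{lemMain}, and put $\mu=\ell\cdot\al\neq0$ and
$\eps=1/(k\cdot z)$. Then
\[
z=\al+\frac{\eps\ii-k\cdot\al}{k\cdot v}\,v .
\]

\medskip\noindent{\bf (a)} \emph{An asymptotic expansion.}
Let $\Gamma$ be the multiplier with $\Gamma_0=\Gamma_k=0$ and $\Gamma_j=1/D_j$ for
the other~$j$. By~\eqref{eqPsi},
\begin{equation}\label{eqFix}
\psi=1+\Gamma\cN(\psi),\qquad\text{where}\quad \cN(\psi)=V\psi-\av{V\psi}\psi .
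\end{equation}
For $j=p\ell$ or $j=k-p\ell$ we have $D_j=p\mu(\eps\ii-p\mu)$. For the other $j$,
both factors of $D_j$ have imaginary part of modulus at least
$c't\av j^{-\tau}$. Expanding in geometric series, we get
\begin{equation}\label{eqGam}
\Gamma\sim\frac\eps\mu\,\Delta+\sum_{n\ge2}\eps^nP_n(\al).
\end{equation}
Here $\Delta_{p\ell}=\Delta_{k-p\ell}=1/p$ for $p\ne0$, and $\Delta_j=0$ otherwise.
Each $P_n$ is a polynomial in $\al$ whose coefficients are multipliers of
polynomial growth in~$j$. The remainder after order $n$ is
$O(t^{-n-1}\av j^{C_n})$. In addition, $|\Gamma_j|\le C/t$ when
$\av j\le t^{1/(2\tau)}$.

Equation~\eqref{eqFix} has a unique formal solution $\sum\eps^n\psi^{(n)}$ with
coefficients in $C^\infty(\T^d)$. Its partial sum $\tilde\psi$ of order $n$ solves
\eqref{eqFix} up to $O(t^{-n-1})$ in~$W^0$. We compare $\psi$ and $\tilde\psi$ in
the norm
\[
\norm f_*=\sup_j\av j^{-2\tau(n+1)}|f_j| ,
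\]
for which $\cN$ is Lipschitz on bounded sets. We use~\eqref{eqFix} for
$\av j\le t^{1/(2\tau)}$, and the boundedness of $\psi_j$ and $\tilde\psi_j$ for
the other~$j$. This gives
\[
\norm{\psi-\tilde\psi}_*\le Ct\ii\norm{\psi-\tilde\psi}_*+O(t^{-n-1}),
\]
so that $\norm{\psi-\tilde\psi}_*=O(t^{-n-1})$. Since $(V\psi)_k=0$, it follows
that $(V\psi^{(n)})_k=0$ for every~$n$.

\medskip\noindent{\bf (b)} \emph{Reduction to a periodic system.}
Substitute $\eps=\mu y$ in~\eqref{eqGam}. We see that $\mu^n\psi^{(n)}$ is a
polynomial in~$\al$. Its value at $\al=0$ is the coefficient of $y^n$ in the
solution $\chi$ of
\[
\chi=1+y\Delta\cN(\chi).
\]
By the implicit function theorem in $W^0$, this solution is analytic for
small~$y$. The polynomials $\mu^n(V\psi^{(n)})_k$ vanish on a set of positive
measure, hence identically. Thus $(V\chi)_k=0$.

By the definition of $\Delta$, we have $\chi=f_1(\ell\cdot x)+e_kf_2(\ell\cdot x)$,
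where $f_1$ and $f_2$ are periodic with mean values $1$ and~$0$. With
$\la=y\av{V\chi}$, the equation for $\chi$ becomes
\begin{equation}\label{eqZS}
\begin{aligned}
f_1'&=2\pi\I\bigl((yh_0-\la)f_1+y\bar h_kf_2\bigr),\\
f_2'&=-2\pi\I\bigl((yh_0-\la)f_2+yh_kf_1\bigr).
\end{aligned}
\end{equation}
The zero Fourier mode of the first equation is the definition of~$\la$, and that
of the second is the identity $(V\chi)_k=0$. For small real $y$, the number $\la$
is thus an eigenvalue of a self-adjoint periodic problem, so it is real. Then
$(\bar f_2,\bar f_1)$ is a second, independent periodic solution. The monodromy
matrix $\cM(y,\la)$ of~\eqref{eqZS} is therefore the identity.

\medskip\noindent{\bf (c)} \emph{Continuation in $y$.}
The matrix $\cM$ is an entire function of $(y,\la)$. Multiplying $f_1$ by
$\ee^{-\I y\Phi/2}$ and $f_2$ by $\ee^{\I y\Phi/2}$ leaves it unchanged, removes
$h_0$ from~\eqref{eqZS}, and replaces $h_k$ by $h_k\ee^{\I y\Phi}$. For real $y$
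with $|y|\eta\le c$ and complex $|\la|\le\frac14$, Picard iteration gives
\begin{align*}
\cM_{11}&=\ee^{-2\pi\I\la}+O(y^2\eta^2),\\
\cM_{21}&=-2\pi\I y\int_0^1h_k\ee^{\I y\Phi}\dd\th
+O\bigl(|\la y|\eta+|y|^3\eta^3\bigr).
\end{align*}
If $c$ is small, the equation $\cM_{11}=1$ has a unique root $\la(y)$ in this disc.
This root is simple, hence analytic in~$y$, and it is $O(y^2\eta^2)$. By~(b), the
analytic function $\cM_{21}(y,\la(y))$ vanishes for small~$y$. So it vanishes for
all $|y|\eta\le c$, and the estimate follows.
\end{proof}

\begin{lemma}\label{lemTube}
The set $\mathcal S$ lies within bounded distance of the line $\R\ell$.
\end{lemma}

\begin{proof}
Every class modulo $\Z\ell$ contains a vector $k$ with
$|k\cdot\al_0|\le|\ell\cdot\al_0|$. If the lemma fails, there is a sequence of
such vectors with $|k|\to\infty$ and $\eta=\max|h_k|>0$. Along this sequence
$\eta\to0$. We have $|k+p\ell|\,|\al_0|\ge(|p|-1)|\ell\cdot\al_0|$ and $V$ is
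analytic, so the functions $h_k$ are uniformly bounded on a fixed complex strip.
By interpolation, $\max|h_k'|=O(\eta^{9/10})$.

Let $P$ be the number of critical points of~$\Phi$. Every value of $\Phi$ is taken
at most $P$ times. We apply Lemma~\ref{lemDirac} to the vectors $k+q\ell$ with
$0\le q<P$, for which $h_{k+q\ell}=\ee^{-2\pi\I q\th}h_k$. Let $\phi$ be a Schwartz
function of integral~$1$ whose Fourier transform is supported in $[-1,1]$, and let
$R=\eta^{-1/2}$. By Fourier inversion, uniformly in $b\in\R$,
\[
\int_0^1R\,\phi\bigl(R(\Phi(\th)-b)\bigr)\,\ee^{-2\pi\I q\th}h_k(\th)\,\dd\th
=O(R^3\eta^3)=O(\eta^{3/2}).
\]
Let $b$ range over a fixed compact set $Y$ of regular values of~$\Phi$. Near each
point of $\Phi\ii(b)$ we take $\Phi$ as the variable of integration. The integral
then differs from
\[
\sum_{\Phi(\th)=b}\ee^{-2\pi\I q\th}\,\frac{h_k(\th)}{|\Phi'(\th)|}
\]
by $O(\eta^{9/10}/R)=O(\eta^{7/5})$. As $q$ varies, these sums form a Vandermonde
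system with at most $P$ nodes, which are uniformly separated. Hence
$h_k=O(\eta^{7/5})$ on $\Phi\ii(Y)$.

We can choose $Y$ so that the complement of $\Phi\ii(Y)$ in $\R/\Z$ is an
arbitrarily small neighbourhood of a fixed finite set. We make it so small that,
in the complex strip slit along $\Phi\ii(Y)$, the slits have harmonic measure at
least $6/7$ at every real point. The two-constants theorem then gives
$\eta=O(\eta^{6/5})$. This is incompatible with $0<\eta\to0$.
\end{proof}

By the assumption of Problem~(C), $\mathcal S$ contains two independent vectors.
Lemma~\ref{lemTube} thus applies to two distinct lines, and $\mathcal S$ is finite.

The convex hull of $\mathcal S$ is a symmetric polytope of dimension at least~$2$.
The function $n\cdot\al_0$ vanishes at none of its vertices and takes both signs.
Since the edge graph is connected, there is an edge whose endpoints $n_+$ and
$n_-$ satisfy $n_+\cdot\al_0>0>n_-\cdot\al_0$. Let $\Lambda$ be a linear form equal
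to $1$ on this edge and less than $1$ on the rest of the polytope. The vectors
$n_+$ and $n_-$ are linearly independent. Put $C_0=n_+\cdot\al_0$, and choose
positive integers $a$ and $b$ such that
\[
k=an_++bn_-\qquad\text{satisfies}\qquad |k\cdot\al_0|\le C_0,\quad |k|>K_0 .
\]
The left-hand side of~\eqref{eqPath}, with $p=a+b$, is a homogeneous rational
function of~$v$. By Lemma~\ref{lemPath} it vanishes on a dense subset of the cone
$\{k\cdot v>K_0|v|\}$, hence identically. We shall see that it has a pole along
the hyperplane $n_+\cdot v=0$.

Each step $n_i$ is a convex combination of $n_+$ and~$n_-$. A partial sum $j$ is
parallel to $n_+$ only if all the preceding steps equal~$n_+$. Likewise, $k-j$ is
parallel to $n_+$ only if all the following steps equal~$n_+$. The order of the
pole of a term of~\eqref{eqPath} is therefore the total length of its initial and
final runs of steps~$n_+$. At least $b$ steps differ from~$n_+$, and if there are
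exactly $b$, they all equal~$n_-$. So the order is at most~$a$. It equals $a$
precisely for the terms made of $i$ steps $n_+$, then $b$ steps $n_-$, then $a-i$
steps~$n_+$. On the hyperplane, the coefficient of $(n_+\cdot v)^{-a}$ is thus
\[
\frac{V_{n_+}^a\,V_{n_-}^b}{b^a\,(b-1)!^2\,(n_-\cdot v)^{a+2b-2}}\;
\sum_{i=0}^a\frac1{i!\,(a-i)!}\;\neq\;0 .
\]
This contradiction proves Theorem~B for Problem~(C). \qed

\appendix
\section{Appendix: proof of Lemma~\ref{lemKAM}}

We omit the index $z$. Constants $C$ depend only on $d$ and~$\ga$. Put
$\be=2\tau+2$, so that $s=3\be$. We fix a small $\eta\le\frac1{10}$, then a
large~$N_0$, and we set $N_{j+1}=N_j^{3/2}$ and $\eps_0=N_0^{-\be}$.

Starting from $G_0=I$ and $M_0=0$, we construct trigonometric polynomials $G_j$
and constant matrices $M_j$ such that, with $R_j=(F-M_j)G_j-\de G_j$,
\begin{equation}\label{eqInd}
\begin{gathered}
|R_j|_0\le N_j^{-\be},\qquad |G_j|_s+|TG_j|_s+|R_j|_s\le N_j^\be,\\
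|G_j-I|_0\le\eta(1-2^{-j}),\qquad |TG_j-I|_0\le\eta(1-2^{-j}).
\end{gathered}
\end{equation}
This holds for $j=0$. Assume that it holds for some $j$, and drop this index.

Let $H=(TG)\ii$. The Neumann series, with the inequality
$|X^n|_s\le n^{s+1}|X|_0^{n-1}|X|_s$, gives $|H-I|_0\le2\eta$ and
$|H|_s\le CN^\be$. By~\eqref{eqTame}, every constant matrix $\mu$ satisfies
\[
|\av{H\mu G}-\mu|_0\le C\eta|\mu|_0,\qquad
|\av{H\mu G}-\mu|_s\le C\eta|\mu|_s+CN^\be|\mu|_0 .
\]
If $\eta$ is small, the equation $\av{H\mu G}=\av{HR}$ therefore has a unique
solution~$\mu$, and $|\mu|_0\le CN^{-\be}$, $|\mu|_s\le CN^\be$. The same two
bounds hold for $R-\mu G$ and for
\[
\Xi=H(R-\mu G).
\]
Since $\av\Xi=0$, Lemma~\ref{lemCoh} provides $Y$ with $\de Y=S_N\Xi$ and
\[
|Y|_0+|TY|_0\le CN^{\tau-\be},\qquad |Y|_s+|TY|_s\le CN^{\tau+\be}.
\]
We set $G_{j+1}=G(I+Y)$ and $M_{j+1}=M+\mu$. By~\eqref{eqLeib},
\[
R_{j+1}=TG\,(\Xi-S_N\Xi)+(R-\mu G)\,Y .
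\]
Using~\eqref{eqTame} again, we obtain
\begin{align*}
|R_{j+1}|_0&\le C\bigl(N^{\be-s}+N^{\tau-2\be}\bigr)\le CN^{-3\be/2-1},\\
|G_{j+1}|_s+|TG_{j+1}|_s+|R_{j+1}|_s&\le CN^{\tau+\be}=CN^{3\be/2-1},\\
|G_{j+1}-G|_0+|TG_{j+1}-TG|_0&\le CN^{\tau-\be}.
\end{align*}
If $N_0$ is large, these estimates give~\eqref{eqInd} at step $j+1$.

The sequences $M_j$, $G_j$ and $TG_j$ converge for the norm $|\cdot|_0$, uniformly
in $(z,F)$. Their limits satisfy \eqref{eqNear} and, coefficient by coefficient,
$\de G=(F-M)G$. Each step involves only finitely many divisors, none of which
vanishes. So each $M_j$ is continuous, and holomorphic along holomorphic families.
These properties pass to the uniform limit. \qed

\end{document}
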